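\documentclass[letterpaper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[totalwidth=480pt,totalheight=680pt]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}[definition]{Conjecture}
\addtokomafont{disposition}{\normalfont\scshape}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{\LARGE Curved walls in the K-stability of toric manifolds}
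\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\small\noindent\textsc{Abstract.}
Donaldson's conjecture, in its form with real coefficients, says that the piecewise linear convex functions on the moment polytope decide whether a toric K\"ahler class contains a metric of constant scalar curvature (cscK). It holds for surfaces, and it is not affected by counterexamples based on an irrational crease. We show that it fails in every dimension $n\geqslant3$. The only obstruction in our example is a convex function whose crease lies on a hyperbolic cylinder.

We also show that near this class no semialgebraic set separates the cscK polarizations from the K-unstable ones. In particular, on a fixed toric threefold there is no bound on the number of components that a destabilizing toric test configuration may need. The construction rests on the paving of a pair of measures in convex order due to W.~Schachermayer and B.~Tschiderer.

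\bigskip\noindent\textit{MSC 2020 subject classifications:} Primary 32Q26, 14M25; secondary 53C55, 52B20, 60G42.

\bigskip\noindent\textit{Keywords and phrases:} K-stability, Delzant polytope, extremal K\"ahler metric, convex order, Bass martingale
\end{abstract}

\section{Introduction}

Let $P\subseteq\R^n$ be a \textit{Delzant polytope}. This means that $P$ is compact and full-dimensional, that its facets have integral normals, and that the primitive normals at each vertex form a basis of $\Z^n$. The vertices may be irrational. The normal fan of $P$ defines a smooth projective toric variety $X$, and $P$ defines a K\"ahler class $\alpha_P\in H^2(X,\R)$, which depends linearly on the support numbers of $P$. Every K\"ahler class on $X$ arises in this way. We normalize so that lattice polytopes correspond to ample line bundles.

On a facet with primitive normal $u$, let $\sigma$ be Euclidean area divided by $|u|$. S.~Donaldson \cite{Don02} related the existence of a K\"ahler metric of constant scalar curvature (cscK) in $\alpha_P$ to the functional
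\begin{equation}\label{eq:L}
\LL_P(f)\coloneqq\int_{\partial P}f\,d\sigma-A_P\int_Pf\,d\vol,\qquad A_P\coloneqq\frac{\sigma(\partial P)}{\vol(P)}.
\end{equation}
We consider it on the cone $\CC(P)$ of lower semicontinuous, $\sigma$-integrable convex functions $f\colon P\to(-\infty,+\infty]$. Such functions are finite on $\inte P$ and integrable over $P$. A convex function is \textit{piecewise linear} if it is the maximum of finitely many affine functions with arbitrary real coefficients.

\begin{definition}
The polytope $P$, or the class $\alpha_P$, is \textit{semistable} if $\LL_P\geqslant0$ on $\CC(P)$, and \textit{unstable} otherwise. A \textit{null function} of a semistable polytope is an $f\in\CC(P)$ with $\LL_P(f)=0$. We call $P$ \textit{PL-stable} if it is semistable and all its piecewise linear null functions are affine.
\end{definition}

By approximation, semistability can be tested on piecewise linear functions, and even on those with rational coefficients. If $\alpha_P$ is rational, the latter describe the toric test configurations, and $\LL_P$ is a positive multiple of the Donaldson--Futaki invariant \cite{Don02}. An unstable rational class is therefore K-unstable in the usual sense.

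The following conjecture goes back to \cite{Don02}. For its formulation with real coefficients, which is usually given more generally for extremal metrics and labelled polytopes, see \cite{Leg11,ACG15,Apo22}.

\begin{conjecture}\label{conj}
If the Delzant polytope $P$ is PL-stable, then $\alpha_P$ contains a cscK metric.
\end{conjecture}

The conjecture holds for $n=2$ \cite{Don02,Don09}. In that dimension it even suffices to test maxima of two affine functions \cite{Don02,WZ11}, so the cscK classes of a toric surface form a semialgebraic set. We show that neither the conjecture nor the semialgebraicity survives in any higher dimension.

\subsection{The convex criterion and the Bass paving}

If all convex functions are admitted, the existence problem is solved.

\begin{theorem}[\cite{Don02,CLS14,CC21}]\label{thm:known}
Let $P$ be a Delzant polytope and $p\in\inte P$. The following are equivalent.
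\begin{enumerate}[label=(\alph*)]
\item The class $\alpha_P$ contains a cscK metric.
\item $P$ is semistable and all its null functions are affine.
\item $\LL_P$ vanishes on affine functions, and there is $\varepsilon>0$ such that $\LL_P(f)\geqslant\varepsilon\int_{\partial P}f\,d\sigma$ for all $f\in\CC(P)$ with $f\geqslant f(p)=0$.
\end{enumerate}
\end{theorem}

Here (b)$\Rightarrow$(c) is \cite[Proposition 5.2.2]{Don02}, (a)$\Rightarrow$(c) is due to Chen--Li--Sheng, and (c)$\Rightarrow$(a) rests on the theorem of Chen--Cheng. An account for arbitrary Delzant polytopes is in \cite{Apo22}. We use two more standard facts. The classes containing an extremal metric form an open set \cite{LS94}. If $\LL_P$ vanishes on affine functions, then every extremal metric in $\alpha_P$ is cscK (see \cite{Apo22}).

Let $\mu_P$ and $\nu_P$ be the probability measures proportional to $\vol|_P$ and to $\sigma$. Then $\LL_P(f)=\sigma(\partial P)\int f\,d(\nu_P-\mu_P)$. Hence $P$ is semistable exactly when $\mu_P$ and $\nu_P$ are in \textit{convex order}.

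W.~Schachermayer and B.~Tschiderer \cite{ST24} decompose any pair in convex order by means of one sequence $(\psi_k)$ of convex functions, namely a rapidly optimizing sequence for the dual problem of stretched Brownian motion. Their cells are the regions on which this sequence stays bounded modulo affine functions:
\begin{equation}\label{eq:paving}
I(p)\coloneqq\operatorname{ri}\Big\{p'\colon\ \sup\big\{\bar\psi(p')\colon k\geqslant1,\ \bar\psi-\psi_k\text{ affine},\ \bar\psi\geqslant0,\ \bar\psi(p)\leqslant1\big\}<\infty\Big\}.
\end{equation}
Recall that a \textit{Bass martingale} has the form $\mathbb E[\nabla v(B_1)\,|\,B_t]$, with $v$ convex and $B$ a Brownian motion with some initial law.

\begin{theorem}[{\cite[Theorems 1.5, 1.6, Corollary 1.7]{ST24}, \cite[Theorem 1.3, Lemma 7.9]{BBST23}}]\label{thm:ST}
Let $\mu,\nu$ be compactly supported probability measures on $\R^n$ in convex order. There are convex functions $\psi_k\colon\R^n\to\R$ with $\sup_k\int\psi_k\,d(\nu-\mu)<\infty$, and a martingale coupling $\mu(dp)\,\pi_p(dp')$ of $\mu$ and $\nu$, with the following properties.
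\begin{enumerate}[label=(\roman*)]
\item The sets \eqref{eq:paving} partition $\R^n$ into relatively open convex cells, with $p\in I(p)$. This partition is the \textup{Bass paving}.
\item For $\mu$-a.e.\ $p$, the closure of $I(p)$ is the closed convex hull of the support of $\pi_p$.
\item There is a Bass martingale from $\mu$ to $\nu$ if and only if one cell has full $\mu$-measure.
\end{enumerate}
\end{theorem}

Comparing the two theorems gives the dictionary that guides this paper.

\begin{proposition}\label{prop:dict}
The class $\alpha_P$ contains a cscK metric if and only if there is a Bass martingale from $\mu_P$ to $\nu_P$.
\end{proposition}

We shall see that the null functions are the convex functions that are affine on almost every cell. So Conjecture \ref{conj} asks whether every nontrivial Bass paving of a Delzant polytope carries a non-affine piecewise linear function of this kind.

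\subsection{The main theorems}

\begin{theorem}[\textsc{A curved null function}]\label{thm:A}
For every $n\geqslant3$ there is a semistable Delzant polytope $P\subseteq\R^n$ whose null functions are exactly the sums of an affine function and a nonnegative multiple of
\begin{equation}\label{eq:fstar}
f_*=\max\Big\{|t|,\ |s|-\lambda,\ s-\eta+\sqrt{(s-\eta)^2+2\kappa}\Big\}.
\end{equation}
Here $s,t$ are two affine coordinates, $\lambda,\eta,\kappa$ are positive constants, and each of the three terms is the strict maximum somewhere in $P$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $P$ is PL-stable.
\item The class $\alpha_P$ contains no extremal metric. In particular, Conjecture \ref{conj} is false.
\item For $n=3$, up to a null set, the Bass paving of $(\mu_P,\nu_P)$ consists of four open cells and uncountably many cells lying in planes $\{s=\textnormal{const}\}$. The latter fill a set of positive volume.
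\end{enumerate}
\end{theorem}

The class $\alpha_P$ that we construct is irrational (Example \ref{ex:trans}), and we do not decide whether Theorem \ref{thm:A} can hold for a lattice polytope. The curved null function does, however, govern the stability of nearby polarizations.

\begin{theorem}[\textsc{A transcendental wall}]\label{thm:B}
The polytope in Theorem \ref{thm:A} can be chosen so that the following holds for every neighbourhood $W$ of $\alpha_P$ in the K\"ahler cone of $X$. A semialgebraic subset of $H^2(X,\R)$ that contains all rational cscK classes in $W$ also contains an unstable rational class in $W$.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be the toric manifold of Theorem \ref{thm:B}.
\begin{enumerate}[label=(\roman*)]
\item Neither the cscK classes nor the extremal classes of $X$ form a semialgebraic set. Neither the K-semistable nor the K-polystable rational classes are the set of rational points of a semialgebraic set.
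\item For every $k$ there is a K-unstable polarization of $X$ whose polytope $P'$ satisfies $\LL_{P'}(f)\geqslant0$ for every maximum $f$ of $k$ affine functions. Thus no toric test configuration whose central fibre has at most $k$ components has negative Donaldson--Futaki invariant.
\end{enumerate}
\end{corollary}

\subsection{An outline of the proofs}

We run the decomposition of \cite{ST24} backwards: we choose the cells first and then build a polytope that splits along them. On each cell a convex function is estimated after subtracting an affine function adapted to that cell.

Our polytopes have the form $\{(x,z)\in\R^2\times\R\colon|z|\leqslant q(x)\}$, with $A_P=1$. Their stability reduces to that of a signed measure in the plane. Its density is $1/c-q$, where $\pm c$ is the last coordinate of the primitive normal of the facet above $x$. We start from a polytope whose top is a fine honeycomb of facets with $c=1$ and with $q$ slightly below $1$. The density is then small and positive. Truncating an edge of the honeycomb creates a thin rectangle with $c=2$, on which the density is close to $-\frac12$.

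We place one such rectangle at the origin, along the $s$-axis. On each line $\{s=\text{const}\}$ its negative mass is balanced by the positive mass in an interval $|t|\leqslant\varphi(s)$. As the density is affine but not constant, the graph of $\varphi$ is a convex arc of a hyperbola. These intervals give the lower-dimensional cells.

The four regions on which $f_*$ is affine are to be the open cells. We balance each of them by truncating many edges near its barycentre. The curvature of the hyperbola then forces every null function to be a multiple of $f_*$ modulo affine functions.

Finally we let $\lambda$ vary in \eqref{eq:fstar}. A semialgebraic description of stability would make a certain integral of $f_*$ a semialgebraic function of $\lambda$. But integration along the hyperbola produces a logarithm.

\subsection{Literature}

The decomposition of a semistable polytope into stable pieces was proposed in \cite{Don02} and studied by G.~Sz\'ekelyhidi \cite{Sze06,Sze08}. The use of the Cartier--Fell--Meyer theorem, and hence of martingale couplings, in this context is due to \cite{Sze08}. Irreducible convex pavings for general pairs in convex order were found by H.~De March and N.~Touzi \cite{DMT19} and by J.~Ob{\l}\'oj and P.~Siorpaes \cite{OS17}. From \cite{ST24} we take their description by boundedness modulo affine functions. Theorem \ref{thm:ST} itself is invoked for Proposition \ref{prop:dict} and Theorem \ref{thm:A}(iii). The estimates on our particular cells are proved directly.

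V.~Apostolov, D.~Calderbank, P.~Gauduchon and C.~T{\o}nnesen-Friedman \cite{ACGT08} found projective bundles on which extremal metrics are obstructed by a crease at an irrational point. J.~Liu \cite{Liu26} used this mechanism to disprove the Yau--Tian--Donaldson conjecture on a fivefold. In these examples the obstruction is a piecewise linear function, which is detected as soon as real coefficients are allowed. That mechanism therefore cannot refute Conjecture \ref{conj}, and the conditions it imposes on the K\"ahler class are semialgebraic.

In the positive direction, existence is equivalent to uniform or completed versions of K-stability \cite{BJ25,DZ25,Tru26}; see \cite{LLS21} for filtrations on toric manifolds. Criteria that can be checked effectively are studied in \cite{Del25,JY26}. Corollary \ref{cor} limits the form that such criteria can take. It also contrasts with finite-dimensional geometric invariant theory, where stability changes along finitely many polyhedral walls \cite{DH98,Tha96}.

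Two devices below have predecessors. Facets with long primitive normals, which carry little boundary measure, appear in the unstable examples of \cite[Section 7]{Don02}. Lemma \ref{lem:vertical} is a fibrewise variant of an estimate of B.~Zhou and X.~Zhu \cite{ZZ08}.

\subsection{Notation and conventions}

\begin{itemize}
\item We write $u_+=\max\{u,0\}$, and $\operatorname{ri}$ for the relative interior.
\item Points of $\R^3$ are written $(x,z)$ with $x\in\R^2$. A Delzant polytope $P\subseteq\R^3$ is \textit{symmetric} if it is invariant under $z\mapsto-z$. Then $P=\{x\in Q,\ |z|\leqslant q(x)\}$ for a polygon $Q$ and a concave function $q$.
\item For such $P$ and a.e.\ $x\in Q$, let $c(x)\geqslant1$ be the absolute value of the last coordinate of the primitive normal at $(x,q(x))$. Let $\rho_P$ be one half of the projection of $\sigma-\vol|_P$ to $Q$. Thus
\begin{equation}\label{eq:rho}
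\rho_P=\Big(\frac1c-q\Big)dx\qquad\text{on }\inte Q.
\end{equation}
The vertical facets contribute a nonnegative measure on $\partial Q$, with piecewise affine density with respect to length.
\item For semialgebraic sets and the Tarski--Seidenberg theorem we refer to \cite{BCR98}.
\end{itemize}

\section{Null functions and the Bass paving}

We use two elementary facts about convex functions.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} The value at the centre of a ball is at most the mean over the ball. Hence a family of nonnegative convex functions that is bounded in $L^1$ of an open set is locally bounded on that set, and therefore on its convex hull.
\item\label{C2} If a convex function is affine along a fixed direction $e$ on a connected open set, then its slope in the direction $e$ is constant there. Indeed, after mollification the Hessian $H\geqslant0$ satisfies $\langle He,e\rangle=0$, so that $He=0$.
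\end{enumerate}

\begin{lemma}\label{lem:cells}
Let $P$ be semistable, and apply Theorem \ref{thm:ST} to $(\mu_P,\nu_P)$.
\begin{enumerate}[label=(\roman*)]
\item A function $f\in\CC(P)$ is null if and only if it is affine on $\overline{I(p)}$ for a.e.\ $p\in P$.
\item Let $O$ be open. Suppose that, after adding affine functions, the $\psi_k$ are nonnegative and form a locally bounded family on $O$. Then $O\subseteq I(p)$ for all $p\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\LL_P(f)=\sigma(\partial P)\int\big(\int f\,d\pi_p-f(p)\big)\mu_P(dp)$. For $p\in\inte P$, let $l_p$ be a supporting affine function of $f$ at $p$. The integrand equals $\int(f-l_p)\,d\pi_p\geqslant0$. It vanishes if and only if the closed convex set $\{f=l_p\}$ contains the support of $\pi_p$. By Theorem \ref{thm:ST}(ii), this means that the set contains $\overline{I(p)}$. Since $p\in I(p)$ and $I(p)$ is relatively open, this holds if and only if $f$ is affine on $\overline{I(p)}$.

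(ii) Normalize the $\psi_k$ as in the statement, and let $\bar\psi=\psi_k+l$ be as in \eqref{eq:paving}. The affine functions $l$ are uniformly bounded below near $p$, and $l(p)\leqslant1$. They therefore form a bounded family, and the supremum in \eqref{eq:paving} is finite on the open set $O$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dict}]
If there is a Bass martingale, then $P$ is semistable by Jensen's inequality, and one cell has full measure. By Lemma \ref{lem:cells}(i) all null functions are affine, so Theorem \ref{thm:known} gives a cscK metric.

Conversely, assume Theorem \ref{thm:known}(c), and normalize so that $\psi_k\geqslant\psi_k(p)=0$. Then $\int_{\partial P}\psi_k\,d\sigma$ is bounded. So is $\int_P\psi_k\,d\vol$, because $\psi_k$ increases along rays from $p$. By \ref{C1} and Lemma \ref{lem:cells}(ii), one cell contains $\inte P$. Now apply Theorem \ref{thm:ST}(iii).
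\end{proof}

The next lemma reduces the main theorems to dimension three.

\begin{lemma}\label{lem:product}
If $P$ is semistable, then so is $P\times[-1,1]$. Its null functions are the functions $(p,u)\mapsto f(p)+\gamma u$, with $f$ null for $P$ and $\gamma\in\R$. If $P$ is unstable, then so is $P\times[-1,1]$.
\end{lemma}

\begin{proof}
Since $A_{P\times[-1,1]}=A_P+1$, we have
\[
\LL_{P\times[-1,1]}(f)=\int_{-1}^1\LL_P(f(\cdot,u))\,du+\int_P\Big(f(p,1)+f(p,-1)-\int_{-1}^1f(p,u)\,du\Big)dp.
\]
The last integrand is nonnegative, and it vanishes exactly when $f(p,\cdot)$ is affine. The claims follow from this and \ref{C2}.
\end{proof}

\section{The construction of the polytopes}\label{sec:constr}

Fix $r\coloneqq10^{-5}$ and $\eta\coloneqq10^{-12}=r^2/100$. For a large integer $R$ put
\[
h\coloneqq R^{-3},\qquad\ell\coloneqq2hR,\qquad M\coloneqq R^3,\qquad q_0\coloneqq1-\eta+\tfrac h2.
\]
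All statements below are meant for sufficiently large $R$, and $o(1)$ refers to $R\to\infty$. Besides $x=(x_1,x_2)$ we use the coordinates
\[
s\coloneqq\tfrac12(x_1+x_2+3h),\qquad t\coloneqq\tfrac12(x_1-x_2),\qquad\text{so that}\quad dx=2\,ds\,dt.
\]
Discs $D(\cdot,\cdot)$, distances, dilations and the origin of the plane refer to $(s,t)$. Normals and $\sigma$ refer to $(x,z)$.

\subsection{A honeycomb}

For $m\in\Z^2$ and $x\in\R^2$ consider the dual norms
\[
\|m\|\coloneqq\tfrac12\big(|m_1|+|m_2|+|m_1+m_2|\big),\qquad|x|_*\coloneqq\max\{|x_1|,|x_2|,|x_1-x_2|\}.
\]
Define a strictly convex function $\chi$ on $\R$ by
\[
\chi(u)\coloneqq\begin{cases}\frac12hu^2,&|u|\leqslant R,\\ hR|u|-\frac12hR^2+R^{-7}(|u|-R)^2,&|u|\geqslant R.\end{cases}
\]
Put $\omega(m)\coloneqq\chi(m_1)+\chi(m_2)+\chi(m_1+m_2)$ and
\[
q^\circ(x)\coloneqq q_0+\min_{m\in\Z^2,\ \|m\|\leqslant M}\big(\omega(m)+\langle m,x\rangle\big),\qquad P^\circ\coloneqq\{|z|\leqslant q^\circ(x)\}.
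\]
For $|u|\leqslant M$ we have $|\chi(u)-hR|u||\leqslant1/R$. Hence $|\omega(m)-\ell\|m\||\leqslant3/R$ in the minimum, and
\begin{equation}\label{eq:qest}
q^\circ\leqslant q_0<1,\qquad\big|q^\circ(x)-q_0+M(|x|_*-\ell)_+\big|\leqslant3/R.
\end{equation}
So $P^\circ$ is a compact polytope with rational vertices. Its projection lies between the hexagons $\{|x|_*\leqslant\ell\}$ and $\{|x|_*\leqslant\ell+2/M\}$.

The lines on which $m_1$, $m_2$ or $m_1+m_2$ is an integer cut the $m$-plane into unimodular triangles. If $\chi$ is interpolated linearly between integers, then $\omega$ becomes a convex function whose maximal domains of linearity are exactly these triangles. The hexagon $\{\|m\|\leqslant M\}$ is a union of such triangles. This has two consequences.

First, the minimizers in the definition of $q^\circ(x)$ are always vertices of a single triangle. So $P^\circ$ satisfies the Delzant condition at every vertex with $z\neq0$.

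Second, a point $m$ with $\|m\|<M$ is a minimizer as soon as it does at least as well as its six neighbours. For $\|m\|\leqslant R$ we have $\omega(m)=h(m_1^2+m_1m_2+m_2^2)$. Hence a point $m$ with $\|m\|<R$ is a minimizer exactly on the hexagon
\begin{equation}\label{eq:hex}
\{x\colon|x-x_m|_*\leqslant h\},\qquad x_m\coloneqq-h(2m_1+m_2,\,m_1+2m_2).
\end{equation}
These hexagons are part of a periodic tiling of the plane. In the coordinates $(s,t)$, its period lattice $\Lambda$ is generated by $(\frac32h,\pm\frac12h)$ and has covolume $\frac32h^2$. On the hexagon \eqref{eq:hex} we have $3h\|m\|=\max\{|s|+3|t|,2|s|\}+O(h)$. So the hexagons with $\|m\|<R$ cover the region
\[
U\coloneqq\big\{\max\{|s|+3|t|,\,2|s|\}\leqslant1.4\,\ell\big\}.
\]

\begin{lemma}\label{lem:resolve}
There is a symmetric Delzant polytope $P^\sharp\subseteq P^\circ$ with rational vertices such that:
\begin{enumerate}[label=(\roman*)]
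\item $P^\sharp$ agrees with $P^\circ$ over $\{|x|_*\leqslant\ell\}$;
\item $cq<1$ on every closed non-vertical facet, so that $\rho_{P^\sharp}$ is a positive measure whose density is bounded away from zero;
\item $\rho_{P^\sharp}$ has density $\eta+o(1)$ on $\{|x|_*\leqslant\ell\}$ and mass $o(\ell^2)$ outside this hexagon.
\end{enumerate}
\end{lemma}

\begin{proof}
The singular cones of the normal fan of $P^\circ$ belong to faces contained in the polygonal curve $\Gamma\coloneqq\partial P^\circ\cap\{z=0\}$. Apply functorial resolution of singularities \cite[Theorem 3.36, Proposition 3.9.1]{Kol07} to the toric variety of $P^\circ$. The resolution is a composition of blow-ups over the singular locus, and it is equivariant for the torus and for the involution induced by $z\mapsto-z$. It is therefore toric, and it carries an invariant effective exceptional divisor $E$ with $-E$ relatively ample.

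For small rational $\delta>0$, the pulled back class minus $\delta E$ is ample. Its polytope $P^\sharp$ is symmetric, Delzant and rational. It is cut out of $P^\circ$ by finitely many inequalities
\[
\langle u,\cdot\rangle\geqslant\min_{P^\circ}\langle u,\cdot\rangle+\delta e_u,
\]
where the normals $u$ and the numbers $e_u\geqslant0$ do not depend on $\delta$, and each minimum is attained only on $\Gamma$.

As $\delta\to0$, the removed part and the new facets shrink to $\Gamma$. This gives (i). On the new facets $c$ is fixed and $q\to0$, while on the old ones $c=1$ and $q\leqslant q_0$. This gives (ii).

The density in (iii) comes from \eqref{eq:rho} and \eqref{eq:qest}. Outside the hexagon, the old facets contribute at most the area of $\{\ell\leqslant|x|_*\leqslant\ell+2/M\}$, which is $O(\ell^2/R)$. The $\sigma$-measure of the new facets tends to zero with $\delta$, and we choose $\delta$ so that it is below $\ell^2/R$.
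\end{proof}

From now on $Q$ is the projection of $P^\sharp$.

\subsection{Truncating edges}

The points of $\Lambda$ are the midpoints of those edges of the tiling that are parallel to the $s$-axis. Put
\[
d(s,t)\coloneqq\max\{|t|,\,|s|-\tfrac h2\},\qquad B_a\coloneqq\{d\leqslant a\}.
\]
The edge through the origin is $B_0$. The rectangle $B_{h/4}$ is covered by the four hexagons with $m=(1,0),(0,1),(0,0),(1,1)$. The corresponding affine pieces of $q^\circ$ are $1-\eta$ plus $s+t$, $s-t$, $\frac h2$ and $\frac h2+2s$, respectively. Therefore
\begin{equation}\label{eq:qloc}
q^\circ=1-\eta+s-d(s,t)\qquad\text{on }B_{h/4}.
\end{equation}
Let $Y\in\Lambda$ satisfy $Y+B_{h/4}\subseteq U$. Then the translated formula holds around $Y$, up to an affine function with integral gradient in $x$. For $0<a<h/10$, the \textit{truncation of size $a$ at $Y$} replaces $q$ by $q-(a-d(\cdot-Y))_+$.

\begin{lemma}\label{lem:trunc}
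Truncating $P^\sharp$ at a given finite set of such points yields a symmetric Delzant polytope. Its normal fan does not depend on the sizes, and its support numbers are affine functions of the sizes with rational coefficients. It satisfies $cq<2$ on every closed non-vertical facet.

The truncation of size $a$ at $Y$ subtracts from $\rho_{P^\sharp}$ a positive measure on $Y+B_a$ with barycentre $Y$ and mass
\begin{equation}\label{eq:V}
V(a)\coloneqq2ha+(4-2h)a^2-\tfrac83a^3.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to consider $Y=0$, because the rectangles $Y+B_{h/10}$ are pairwise disjoint. By \eqref{eq:qloc} and concavity, the truncation adds the two inequalities $\pm z\leqslant1-\eta+s-a$. Their primitive normals are
\[
(1,1,\mp2)=(1,0,\mp1)+(0,1,\mp1).
\]
Each inequality cuts off one edge over $B_0$, and no vertices except the ends of that edge. This is the toric blow-up of an invariant curve, which preserves the Delzant condition.

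The new facets lie over $B_a$, and on them $c=2$ and $q<1$. By \eqref{eq:rho} the density drops by $\frac12-(a-d)$ on $B_a$. This function is positive and centrally symmetric. Since $B_b$ has $dx$-area $4b(h+2b)$, its integral is $2a(h+2a)-\int_0^a4b(h+2b)\,db=V(a)$.
\end{proof}

Note that $V'>0$ and $V''>0$ on $(0,h/10)$. Put
\[
a_0\coloneqq\tfrac14\eta h,\qquad\kappa\coloneqq\tfrac12a_0(1-a_0).
\]
Let $P_0$ be the truncation of $P^\sharp$ of size $a_0$ at the origin, and let $\rho_0\coloneqq\rho_{P_0}$.

\subsection{Twelve clusters}

After dilation by $1/\ell$, the polygon $Q$ converges to $H\coloneqq\{|s|+|t|\leqslant1,\ |t|\leqslant\frac12\}$. Let $H_1,\dots,H_4$ be the parts of $H$ on which $t\geqslant|s|$, $-t\geqslant|s|$, $s\geqslant|t|$ and $-s\geqslant|t|$, respectively. With respect to $ds\,dt$, their areas $|H_i|$ are $\frac14,\frac14,\frac12,\frac12$, and their barycentres are
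\[
b_1=-b_2=(0,\tfrac13),\qquad b_3=-b_4=(\tfrac12,0).
\]
The closed disc $D(b_i,\frac1{10})$ lies in the interiors of $H_i$ and of $U/\ell$.

For each $i$ fix an equilateral triangle with centre $b_i$ and circumradius $r/2$. Dilate it by $\ell$, and let $Y_{i1},Y_{i2},Y_{i3}$ be points of $\Lambda$ nearest to its vertices. Let $S$ be the set of nonzero points of $\Lambda$ in $D(0,r\ell/4)$. Then $S=-S$ and
\begin{equation}\label{eq:N}
N\coloneqq\#S=\big(\tfrac\pi{24}+o(1)\big)r^2\ell^2/h^2.
\end{equation}
The twelve \textit{clusters} $Y_{ij}+S$ are disjoint, and $Y_{ij}+S+B_{h/4}\subseteq D(\ell b_i,r\ell)$.

Each cluster receives a parameter in
\[
\Omega\coloneqq\{(a,v)\in\R\times\R^4\colon0<|v|<a<h/20\}.
\]
We split the cluster into pairs $Y_{ij}\pm e$ with $e\in S$. At eight fixed pairs we truncate with the eight sizes $a\pm v_1,\dots,a\pm v_4$, one size for each pair. At all other pairs we truncate with size $a$. The subtracted measure has barycentre $Y_{ij}$. Since $V$ is cubic, its mass is
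\begin{equation}\label{eq:y}
y(a,v)\coloneqq NV(a)+2V''(a)|v|^2.
\end{equation}
The map $y\colon\Omega\to\R$ is a submersion, and its image contains $(0,NV(h/20))$.

For $\xi=(\xi_{ij})\in\Omega^{12}$, let $P_\xi$ be the Delzant polytope obtained from $P_0$ in this way, and write $y_{ij}(\xi)\coloneqq y(\xi_{ij})$. All $P_\xi$ have the same normal fan, and
\begin{equation}\label{eq:rhoxi}
\rho_{P_\xi}=\rho_0-\sum_{i,j}y_{ij}(\xi)\,\tau^\xi_{ij},
\end{equation}
where $\tau^\xi_{ij}$ is a probability measure on $D(\ell b_i,r\ell)$ with barycentre $Y_{ij}$. Consider the semialgebraic set
\[
\MM\coloneqq\Big\{\xi\in\Omega^{12}\colon\ \sum_{i,j}y_{ij}(\xi)\,l(Y_{ij})=\int l\,d\rho_0\ \text{ for }l=1,s,t\Big\}.
\]
For $\xi\in\MM$ we have $A_{P_\xi}=1$, and $\LL_{P_\xi}$ vanishes on affine functions.

\begin{lemma}\label{lem:dense}
The rational points are dense in $\MM$.
\end{lemma}

\begin{proof}
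Since $P_0$ has rational vertices, $\MM$ is defined by linear equations for the $y_{ij}$ with rational coefficients. Given $\xi\in\MM$, choose a rational solution $(y'_{ij})$ close to $(y_{ij}(\xi))$.

For $\xi_{ij}=(a,v)$, choose a rational $a'$ close to $a$. By \eqref{eq:y}, the equation $y(a',v')=y'_{ij}$ prescribes for $|v'|^2$ a positive rational value close to $|v|^2$. By Lagrange's four-square theorem this sphere has a rational point. By stereographic projection its rational points are dense. So $v'$ can be taken rational and close to $v$.
\end{proof}

\section{The decomposition of the functional}

We first reduce $\LL_{P_\xi}$ to the plane. For $f\in\CC(P_\xi)$ put
\[
g(x)\coloneqq f(x,0),\qquad\tilde f(x,z)\coloneqq\tfrac12\big(f(x,z)+f(x,-z)\big)-g(x)\geqslant0.
\]
The function $g$ is bounded below and is at most the even part of $f$. So both functions are integrable for $\sigma$ and for $\vol$.

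\begin{lemma}[\textsc{Reduction to the plane}]\label{lem:vertical}
For $\xi\in\MM$ there is $\varepsilon>0$ such that
\begin{equation}\label{eq:vertical}
\LL_{P_\xi}(f)\geqslant2\int g\,d\rho_{P_\xi}+\varepsilon\int_{P_\xi}\tilde f\,d\vol,\qquad f\in\CC(P_\xi).
\end{equation}
If the last integral vanishes, then $f(x,z)=g(x)+\gamma z$ for a constant $\gamma$, and $\LL_{P_\xi}(f)=2\int g\,d\rho_{P_\xi}$.
\end{lemma}

\begin{proof}
By symmetry, $\LL_{P_\xi}(f)=2\int g\,d\rho_{P_\xi}+\LL_{P_\xi}(\tilde f)$. The function $\tilde f(x,\cdot)$ is even, convex and zero at $0$, so $\int_{-q}^q\tilde f\,dz\leqslant q\tilde f(x,q)$. Dropping the vertical facets, we obtain
\[
\LL_{P_\xi}(\tilde f)\geqslant\int_Q\Big(\frac2c-q\Big)\tilde f(x,q(x))\,dx.
\]
By Lemma \ref{lem:trunc} we have $2/c-q\geqslant\varepsilon q$ for some $\varepsilon>0$. This gives \eqref{eq:vertical}. If $\tilde f=0$ a.e., then $f$ is affine in $z$ on $\inte P_\xi$, and \ref{C2} applies. The resulting formula extends to the boundary, where a lower semicontinuous convex function equals its radial limits.
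\end{proof}

\subsection{The thin cells}

Let
\[
\Delta(s)\coloneqq(s-\eta)^2+2\kappa,\qquad\varphi(s)\coloneqq s-\eta+\sqrt{\Delta(s)}=\frac{2\kappa}{\sqrt{\Delta(s)}+\eta-s}.
\]
The function $\varphi$ is strictly convex, and $\varphi'=\varphi/\sqrt\Delta$. On $Q$ we have $s=o(1)$, and therefore
\begin{equation}\label{eq:phi}
\varphi=\big(\tfrac18+o(1)\big)h,\qquad0<\varphi'<1.
\end{equation}
Define the band
\[
F\coloneqq\big\{|s|\leqslant\tfrac h2+a_0,\ |t|\leqslant\varphi(s)\big\},
\]
so that $B_{a_0}\subseteq F\subseteq B_{h/4}$.

\begin{lemma}\label{lem:band}
Let $g$ be convex and finite on $\inte Q$. Then $\int_Fg\,d\rho_0\geqslant0$. Equality holds if and only if $g$ is affine on each segment $F\cap\{s=\textnormal{const}\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:rho} and \eqref{eq:qloc}, the density of $\rho_0$ on $F$ is
\[
\varrho(s,t)=\eta-s+\max\{|t|,a_0\}-\tfrac12\mathbf 1_{\{|t|<a_0\}}.
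\]
It is even in $t$, negative for $|t|<a_0$, and positive for $|t|>a_0$. Put $G(s,u)\coloneqq\int_0^u\varrho(s,t)\,dt$. For $a_0\leqslant u\leqslant\varphi(s)$,
\begin{equation}\label{eq:G}
G(s,u)=\tfrac12u^2+(\eta-s)u-\kappa=\tfrac12\big((u-s+\eta)^2-\Delta(s)\big).
\end{equation}
Hence $G(s,\varphi(s))=0$, and on each segment $\varrho$ annihilates the affine functions of $t$.

Subtract from $g(s,\cdot)$ the affine function that agrees with it at $t=\pm a_0$. The difference is $\leqslant0$ for $|t|<a_0$ and $\geqslant0$ for $|t|>a_0$. So its product with $\varrho$ is nonnegative, and the product has integral zero only if the difference vanishes. It remains to integrate in $s$ and use the continuity of $g$.
\end{proof}

\subsection{The open cells}

For $0<\lambda<h/8$ let
\[
f_\lambda\coloneqq\max\{|t|,\ |s|-\lambda,\ \varphi(s)\}.
\]
Let $C_1^\lambda,\dots,C_4^\lambda$ be the closed convex subsets of $Q$ on which $f_\lambda$ equals $t$, $-t$, $s-\lambda$ and $-s-\lambda$, respectively. By \eqref{eq:phi}, the equation $|s|-\lambda=\varphi(s)$ has exactly two solutions $s_-(\lambda)<0<s_+(\lambda)$ in the range of $s$ on $Q$, and $|s_\pm|<h/3$. The complement of the four cells is
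\[
F^\lambda\coloneqq\{s_-<s<s_+,\ |t|<\varphi(s)\}\subseteq F.
\]
The cells $C_1^\lambda$ and $C_2^\lambda$ meet $F$ only in its boundary. For $i=3,4$, each segment $F\cap\{s=\text{const}\}$ that meets $\inte C_i^\lambda$ can be prolonged in both directions inside $\inte C_i^\lambda$. Thus
\begin{equation}\label{eq:hull}
\inte C_i^\lambda\ \text{ is the convex hull of }\ (\inte C_i^\lambda)\setminus F,\qquad i=1,\dots,4.
\end{equation}

Let $\beta$ be the restriction of $\rho_0$ to $Q\setminus F$. It agrees there with $\rho_{P^\sharp}$, so it is a positive measure. The four cells cover $Q\setminus F$ and overlap only in $\beta$-null sets. We define numbers $y_{ij}^\lambda$ by requiring
\begin{equation}\label{eq:balance}
\sum_{j=1}^3y_{ij}^\lambda\,l(Y_{ij})=\int_{C_i^\lambda}l\,d\beta\qquad\text{for all affine }l\text{ and }i=1,\dots,4.
\end{equation}
They depend continuously on $\lambda$.

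\begin{lemma}\label{lem:masses}
Each $y_{ij}^\lambda$ lies in $y(\Omega)$. If $y_{ij}(\xi)=y_{ij}^\lambda$ for all $i,j$, then $\xi\in\MM$.
\end{lemma}

\begin{proof}
Dilate the plane by $1/\ell$ and divide all masses by $2\eta\ell^2$. By Lemma \ref{lem:resolve}(iii), and since $h=o(\ell)$, the restriction of $\beta$ to $C_i^\lambda$ then converges in total variation to $ds\,dt$ on $H_i$, uniformly in $\lambda$. The points $Y_{ij}$ converge to the vertices of a triangle with barycentre $b_i$. In the original scale this gives
\[
y_{ij}^\lambda=\big(\tfrac23|H_i|+o(1)\big)\eta\ell^2\in(0,\eta\ell^2).
\]
On the other hand, \eqref{eq:V} and \eqref{eq:N} give
\[
NV(h/20)\geqslant Nh^2/10=\big(\tfrac\pi{240}+o(1)\big)r^2\ell^2>\eta\ell^2.
\]
This proves the first claim. For the second, sum \eqref{eq:balance} over $i$ and note that $\int_Fl\,d\rho_0=0$ by Lemma \ref{lem:band}.
\end{proof}

\begin{proposition}[\textsc{Decomposition in the plane}]\label{prop:plane}
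Let $\tau_{ij}$ be any probability measures on $D(\ell b_i,r\ell)$ with barycentres $Y_{ij}$, and put $\rho^\lambda\coloneqq\rho_0-\sum_{i,j}y_{ij}^\lambda\tau_{ij}$. Let $g$ be a lower semicontinuous, $\rho_{P^\sharp}$-integrable convex function on $Q$, and let $l_i$ be a supporting affine function of $g$ at $\ell b_i$. Then
\begin{equation}\label{eq:plane}
\int g\,d\rho^\lambda\geqslant\int_Fg\,d\rho_0+\frac12\sum_{i=1}^4\int_{C_i^\lambda}(g-l_i)\,d\beta\geqslant0.
\end{equation}
The left side vanishes if and only if $g$ is the sum of an affine function and a nonnegative multiple of $f_\lambda$.
\end{proposition}

\begin{proof}
Put $g_i\coloneqq g-l_i\geqslant0$. By \eqref{eq:balance},
\begin{equation}\label{eq:split}
\int g\,d\rho^\lambda=\int_Fg\,d\rho_0+\sum_{i=1}^4\Big(\int_{C_i^\lambda}g_i\,d\beta-\sum_{j=1}^3y_{ij}^\lambda\int g_i\,d\tau_{ij}\Big).
\end{equation}
Rescale as in the previous proof. Then $\sum_jy_{ij}^\lambda=\beta(C_i^\lambda)\leqslant1$, and $\beta\geqslant\frac12\,ds\,dt$ on $D(b_i,\frac1{10})\subseteq C_i^\lambda$. Using $g_i(b_i)=0$, convexity and \ref{C1}, we find
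\[
\sup_{D(b_i,r)}g_i\leqslant20r\sup_{D(b_i,1/20)}g_i\leqslant20r\cdot\frac{400}\pi\int_{D(b_i,1/10)}g_i\,ds\,dt\leqslant\frac12\int_{C_i^\lambda}g_i\,d\beta.
\]
Together with \eqref{eq:split} and Lemma \ref{lem:band}, this proves \eqref{eq:plane}.

The function $f_\lambda$ is affine on each $C_i^\lambda$ and constant on each segment $F\cap\{s=\text{const}\}$. So \eqref{eq:split} vanishes for $f_\lambda$, as it does for affine functions.

Conversely, suppose $\int g\,d\rho^\lambda=0$. By \eqref{eq:plane} and \eqref{eq:hull}, we have $g=l_i$ on $C_i^\lambda$. By Lemma \ref{lem:band}, $g$ is affine in $t$ on $F^\lambda$. After subtracting $\frac12(l_1+l_2)$, we may assume that
\[
l_1=-l_2=\gamma_0+\gamma_1s+\gamma_2t.
\]
The points $(s,\pm\varphi(s))$ with $s_-<s<s_+$ lie in $C_1^\lambda$ and $C_2^\lambda$, respectively. Interpolating between them gives
\[
g(s,t)=\gamma_2\varphi(s)+t\,\frac{\gamma_0+\gamma_1s}{\varphi(s)}\qquad\text{on }F^\lambda.
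\]
By \ref{C2} the fraction is constant. Since $\varphi$ is not affine on $(s_-,s_+)$, this forces $\gamma_0=\gamma_1=0$. Convexity then gives $\gamma_2\geqslant0$.

Thus $g-\gamma_2f_\lambda$ vanishes on $C_1^\lambda\cup C_2^\lambda\cup F^\lambda$. For $i=3,4$ it is affine on $C_i^\lambda$, and it vanishes on the two non-parallel segments $C_i^\lambda\cap C_1^\lambda$ and $C_i^\lambda\cap C_2^\lambda$. Hence it vanishes on $C_i^\lambda$ as well.
\end{proof}

We now fix $R$ so large that all the above holds, and return to dimension three.

\begin{proposition}\label{prop:null}
Let $\lambda,\lambda'\in(0,h/8)$ be distinct, and let $\xi\in\Omega^{12}$.
\begin{enumerate}[label=(\roman*)]
\item If $y_{ij}(\xi)=y_{ij}^\lambda$ for all $i,j$, then $P_\xi$ is semistable. Its null functions are the sums of an affine function and a nonnegative multiple of $f_\lambda$.
\item If $y_{ij}(\xi)=(1-\theta)y_{ij}^\lambda+\theta y_{ij}^{\lambda'}$ for all $i,j$, where $0<\theta<1$, then $\xi\in\MM$ and $\alpha_{P_\xi}$ contains a cscK metric.
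\end{enumerate}
\end{proposition}

\begin{proof}
In both cases $\xi\in\MM$, by Lemma \ref{lem:masses} and because the equations of $\MM$ are linear in the $y_{ij}$. Take $\tau_{ij}=\tau_{ij}^\xi$ in Proposition \ref{prop:plane}.

In case (i), \eqref{eq:rhoxi} gives $\rho_{P_\xi}=\rho^\lambda$. The claim follows from Lemma \ref{lem:vertical} and Proposition \ref{prop:plane}.

In case (ii) we have $\rho_{P_\xi}=(1-\theta)\rho^\lambda+\theta\rho^{\lambda'}$. So $P_\xi$ is semistable, and modulo affine functions a null function equals both $\gamma f_\lambda$ and $\gamma'f_{\lambda'}$ for some $\gamma,\gamma'\geqslant0$. The affine function $\gamma f_\lambda-\gamma'f_{\lambda'}$ equals $(\gamma-\gamma')t$ near $\ell b_1$ and $-(\gamma-\gamma')t$ near $\ell b_2$. Hence it is zero and $\gamma=\gamma'$. Evaluating it at $\ell b_3$ gives $\gamma(\lambda'-\lambda)=0$. So all null functions are affine, and Theorem \ref{thm:known} applies.
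\end{proof}

\subsection{The logarithm}

Put $\Phi(\lambda)\coloneqq\int f_\lambda\,d\rho_0$. Since $f_\lambda$ is affine on each $D(\ell b_i,r\ell)$, formula \eqref{eq:rhoxi} gives
\begin{equation}\label{eq:Lf}
\tfrac12\LL_{P_\xi}(f_\lambda)=\Phi(\lambda)-\sum_{i,j}y_{ij}(\xi)f_\lambda(Y_{ij}),\qquad\xi\in\MM.
\end{equation}

\begin{lemma}\label{lem:log}
There is a semialgebraic function $\Psi$ on $(0,h/8)$, defined over $\mathbb Q$, such that
\begin{equation}\label{eq:log}
\Phi(\lambda)=\Psi(\lambda)-2\kappa^2\log\frac{\varphi(s_+(\lambda))}{\varphi(s_-(\lambda))}.
\end{equation}
Consequently, $\Phi$ is not semialgebraic on any open interval.
\end{lemma}

\begin{proof}
All polynomials in this proof have rational coefficients. Let $k_\lambda\coloneqq\max\{|t|,|s|-\lambda\}$. The integral $\int k_\lambda\,d\rho_0$ is piecewise polynomial in $\lambda$. The difference $f_\lambda-k_\lambda$ vanishes outside $F^\lambda$, and on $F^\lambda$ it equals $\int_{(|s|-\lambda)_+}^{\varphi(s)}\mathbf 1_{\{|t|<u\}}\,du$. As $dx=2\,ds\,dt$, we get
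\[
\int(f_\lambda-k_\lambda)\,d\rho_0=4\int_{s_-}^{s_+}\int_{(|s|-\lambda)_+}^{\varphi(s)}G(s,u)\,du\,ds.
\]
By \eqref{eq:G}, a primitive of $G(s,\cdot)$ on $[a_0,\varphi(s)]$ is $\frac16(u-s+\eta)^3-\frac12\Delta(s)(u-s+\eta)$. Its value at $u=\varphi(s)$ is $-\frac13\Delta(s)^{3/2}$. So the inner integral is $-\frac13\Delta(s)^{3/2}$ plus a piecewise polynomial function of $(s,\lambda)$. Moreover,
\[
\int\Delta^{3/2}\,ds=\tfrac14(s-\eta)\big((s-\eta)^2+5\kappa\big)\sqrt\Delta+\tfrac32\kappa^2\log\varphi.
\]
Since $s_\pm$ are semialgebraic over $\mathbb Q$, this proves \eqref{eq:log}.

By \eqref{eq:phi}, the functions $\varphi$ and $s_+$ are strictly increasing and $s_-$ is strictly decreasing. So the quotient in \eqref{eq:log} is a continuous, strictly increasing semialgebraic function of $\lambda$. If $\Phi$ were semialgebraic on an open interval, the same would hold for the logarithm, which is false.
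\end{proof}

\section{The proofs of Theorems \ref{thm:A}, \ref{thm:B}, and Corollary \ref{cor}}\label{sec:proofs}

Put $\lambda_*\coloneqq h/16$. By Lemma \ref{lem:masses} we can fix $\xi_*\in\MM$ with $y_{ij}(\xi_*)=y_{ij}^{\lambda_*}$ for all $i,j$. We prove both theorems for
\[
P\coloneqq P_{\xi_*}\times[-1,1]^{n-3},\qquad f_*\coloneqq f_{\lambda_*}.
\]

\begin{proof}[Proof of Theorem \ref{thm:A}]
Semistability and the description of the null functions follow from Proposition \ref{prop:null}(i) and Lemma \ref{lem:product}.

(i) Over the nonempty open set $F^{\lambda_*}$, the function $f_*$ equals $\varphi(s)$, which is strictly convex in $s$. So a null function is piecewise linear only if it is affine.

(ii) By Theorem \ref{thm:known}, the class contains no cscK metric. As $\LL_P$ vanishes on affine functions, it contains no extremal metric either.

(iii) Let $n=3$, and let $\widehat C_i$ be the part of $P$ over $C_i\coloneqq C_i^{\lambda_*}$. Fix $i$, and normalize the functions of Theorem \ref{thm:ST} so that $\psi_k\geqslant\psi_k(\ell b_i,0)=0$. By \eqref{eq:vertical} and \eqref{eq:plane} with $l_i=0$,
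\[
\int_{C_i}\psi_k(\cdot,0)\,d\beta+\varepsilon\int_P\tilde\psi_k\,d\vol\leqslant\LL_P(\psi_k),
\]
and the right side is bounded in $k$. By \ref{C1} and \eqref{eq:hull}, the family $\psi_k(\cdot,0)$ is locally bounded on $\inte C_i$. The even part of $\psi_k$ in $z$ is $\psi_k(\cdot,0)+\tilde\psi_k$. So the $\psi_k$ are bounded in $L^1$ of the part of $P$ over any compact subset of $\inte C_i$. By \ref{C1} they are locally bounded on $\inte\widehat C_i$.

By Lemma \ref{lem:cells}(ii), the set $\inte\widehat C_i$ lies in one cell. This cell is contained in $P$ by Theorem \ref{thm:ST}(ii), and $f_*$ is affine on it by Lemma \ref{lem:cells}(i). It therefore equals $\inte\widehat C_i$.

For a.e.\ point $p$ over $F^{\lambda_*}$, the function $f_*$ is affine on $I(p)$. Since $f_*=\varphi(s)$ near $p$, the coordinate $s$ is constant on $I(p)$. These points form a set of positive volume, so there are uncountably many such cells.
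\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The map $\xi\mapsto\alpha(\xi)\coloneqq\alpha_{P_\xi\times[-1,1]^{n-3}}$ is affine with rational coefficients. By Lemma \ref{lem:product} and Theorem \ref{thm:known}, the class $\alpha(\xi)$ is cscK, or unstable, whenever $\alpha_{P_\xi}$ is.

Let $\mathcal B\subseteq\Omega^{12}$ be an open ball around $\xi_*$ with $\alpha(\mathcal B)\subseteq W$, and put $\mathcal N\coloneqq\mathcal B\cap\MM$. The map $\xi\mapsto(y_{ij}(\xi))$ is open, so the image of $\mathcal B$ contains a ball around $y^{\lambda_*}$. Choose an open interval $J\ni\lambda_*$ such that $y^\lambda$ lies in this ball for all $\lambda\in J$. Define
\[
\mathcal N_+\coloneqq\{\xi\in\mathcal N\colon\alpha_{P_\xi}\text{ is cscK}\},\qquad\mathcal N_-\coloneqq\{\xi\in\mathcal N\colon\LL_{P_\xi}(f_\lambda)<0\text{ for some }\lambda\in J\}.
\]
Both sets are open in $\mathcal N$. For $\mathcal N_-$ this follows from \eqref{eq:Lf}. For $\mathcal N_+$ it follows from \cite{LS94}, since for $\xi\in\MM$ extremal metrics are cscK.

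Let $\lambda\neq\lambda'$ be in $J$. For every $\theta\in(0,1)$, Proposition \ref{prop:null}(ii) gives a point of $\mathcal N_+$ with masses $(1-\theta)y^\lambda+\theta y^{\lambda'}$. The right side of \eqref{eq:Lf} is affine in the masses and vanishes at $y^\lambda$. Letting $\theta\to0$, we obtain
\begin{equation}\label{eq:inf}
\inf_{\xi\in\mathcal N_+}\LL_{P_\xi}(f_\lambda)=0,\qquad\lambda\in J.
\end{equation}

Now suppose that a semialgebraic set $Z$ contains all rational cscK classes in $W$ and no unstable rational class in $W$. Let $Z'\coloneqq\mathcal N\cap\alpha^{-1}(Z)$, and let $Z^\circ$ be its interior relative to $\mathcal N$. Both sets are semialgebraic.

By Lemma \ref{lem:dense}, the set $Z'\cap\mathcal N_+$ is dense in $\mathcal N_+$. As $Z'$ is a finite union of locally closed sets, its boundary in $\mathcal N$ is nowhere dense. Hence $Z^\circ\cap\mathcal N_+$ is dense in $\mathcal N_+$ as well. The relatively open set $Z^\circ\cap\mathcal N_-$ has no rational point, so it is empty by Lemma \ref{lem:dense}.

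With \eqref{eq:inf}, these two facts give $\inf_{\xi\in Z^\circ}\LL_{P_\xi}(f_\lambda)=0$ for all $\lambda\in J$. By \eqref{eq:Lf} this reads
\[
\Phi(\lambda)=\sup_{\xi\in Z^\circ}\sum_{i,j}y_{ij}(\xi)f_\lambda(Y_{ij}),\qquad\lambda\in J.
\]
The sum is a polynomial in $(\xi,\lambda)$. By the Tarski--Seidenberg theorem, $\Phi$ is then semialgebraic on $J$. This contradicts Lemma \ref{lem:log}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The set of cscK classes contains no unstable class, so by Theorem \ref{thm:B} it is not semialgebraic. It is the intersection of the set of extremal classes with the semialgebraic set of classes for which \eqref{eq:L} vanishes on affine functions. Hence the set of extremal classes is not semialgebraic either.

Rational cscK classes are K-polystable \cite{BDL20}, while unstable rational classes are not K-semistable. So the remaining claims also follow from Theorem \ref{thm:B}.

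(ii) Let $l_1,\dots,l_k$ be affine. The number $\LL_{P'}(\max_il_i)$ is a semialgebraic function of the support numbers of $P'$ and the coefficients of the $l_i$, as one sees by triangulating the domains of linearity. Hence the set $Z_k$ of K\"ahler classes for which all these numbers are nonnegative is semialgebraic.

It contains all cscK classes. By Theorem \ref{thm:B} it contains an unstable rational class, and a multiple of that class is the required polarization. Finally, the components of the central fibre of a toric test configuration correspond to the maximal domains of linearity of its function \cite{Don02}.
\end{proof}

\section{Examples}

The first example shows, without any polytope, how a curved cell excludes piecewise linear functions. It is modelled on \cite[Example 6.2]{ST24}, which is credited there to M.~Beiglb\"ock and K.~Ciosmak.

\begin{example}
Let $u_j$ be the uniform distribution on the circle of radius $j$ in $\R^2$. Splitting along rays couples $u_2$ with $\frac12(u_1+u_3)$. The function $|x_1|$ has the same integral for both measures, so a piecewise linear function detects that this pair is reducible.

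Now add a cell in the middle by setting
\[
\mu\coloneqq\tfrac13(\delta_0+2u_2),\qquad\nu\coloneqq\tfrac13(2u_1+u_3).
\]
Send $\delta_0$ to $u_1$ and split $u_2$ as before. A finite convex function $g$ then satisfies $\int g\,d\mu=\int g\,d\nu$ exactly when it is affine on the unit disc and on each radial segment from radius $1$ to radius $3$. The function $(|x|-1)_+$ has this property.

Suppose that $g$ has it too and is piecewise linear. Normalize $g$ to vanish on the disc. Its zero set is then a polyhedron containing the disc, and hence a neighbourhood of all but finitely many points of the unit circle. So $g$ vanishes on all but finitely many of the segments, and by continuity on the whole disc of radius $3$. In Theorem \ref{thm:A} the two hyperbolic arcs play the role of the unit circle. \hfill$\Diamond$
\end{example}

\begin{example}\label{ex:trans}
For the parameter $\xi_*$ of Section \ref{sec:proofs}, formulas \eqref{eq:Lf} and \eqref{eq:log} give
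\[
\sum_{i,j}y_{ij}(\xi_*)f_*(Y_{ij})=\Psi(\lambda_*)-2\kappa^2\log\frac{\varphi(s_+(\lambda_*))}{\varphi(s_-(\lambda_*))}.
\]
The left side is a polynomial in $\xi_*$ with rational coefficients. On the right, $\Psi(\lambda_*)$ is algebraic, and the quotient is an algebraic number greater than $1$. By the Hermite--Lindemann theorem the right side is transcendental.

So some truncation has transcendental size $a$. The short edges of the corresponding facet have lattice length $2a$, and therefore $\alpha_P$ has transcendental degree on an invariant curve of $X$. \hfill$\Diamond$
\end{example}

{\footnotesize
\begin{thebibliography}{ACGT08}
\bibitem[ACG15]{ACG15} V.~Apostolov, D.~Calderbank and P.~Gauduchon. Ambitoric geometry II: extremal toric surfaces and Einstein 4-orbifolds. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.
\bibitem[ACGT08]{ACGT08} V.~Apostolov, D.~Calderbank, P.~Gauduchon and C.~T{\o}nnesen-Friedman. Hamiltonian 2-forms in K\"ahler geometry III: extremal metrics and stability. \textit{Invent. Math.} 173, 2008.
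\bibitem[Apo22]{Apo22} V.~Apostolov. The K\"ahler geometry of toric manifolds. Lecture notes, arXiv:2208.12493.
\bibitem[BBST23]{BBST23} J.~Backhoff-Veraguas, M.~Beiglb\"ock, W.~Schachermayer and B.~Tschiderer. The structure of martingale Benamou--Brenier in $\R^d$. arXiv:2306.11019. Numbering as cited in \cite{ST24}.
\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste and M.-F.~Roy. \textit{Real Algebraic Geometry}. Springer, 1998.
\bibitem[BDL20]{BDL20} R.~Berman, T.~Darvas and C.~H.~Lu. Regularity of weak minimizers of the K-energy and applications to properness and K-stability. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.
\bibitem[BJ25]{BJ25} S.~Boucksom and M.~Jonsson. On the Yau--Tian--Donaldson conjecture for weighted cscK metrics. Preprint, 2025.
\bibitem[CC21]{CC21} X.~Chen and J.~Cheng. On the constant scalar curvature K\"ahler metrics (II): existence results. \textit{J. Amer. Math. Soc.} 34, 2021.
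\bibitem[CLS14]{CLS14} B.~Chen, A.-M.~Li and L.~Sheng. Uniform K-stability for extremal metrics on toric varieties. \textit{J. Differential Equations} 257, 2014.
\bibitem[Del25]{Del25} T.~Delcroix. On the effective YTD conjecture. Preprint.
\bibitem[DH98]{DH98} I.~Dolgachev and Y.~Hu. Variation of geometric invariant theory quotients. \textit{Publ. Math. IH\'ES} 87, 1998.
\bibitem[DMT19]{DMT19} H.~De March and N.~Touzi. Irreducible convex paving for decomposition of multidimensional martingale transport plans. \textit{Ann. Probab.} 47, 2019.
\bibitem[Don02]{Don02} S.~K.~Donaldson. Scalar curvature and stability of toric varieties. \textit{J. Differential Geom.} 62, 2002.
\bibitem[Don09]{Don09} S.~K.~Donaldson. Constant scalar curvature metrics on toric surfaces. \textit{Geom. Funct. Anal.} 19, 2009.
\bibitem[DZ25]{DZ25} T.~Darvas and K.~Zhang. A YTD correspondence for constant scalar curvature metrics. Preprint, 2025.
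\bibitem[JY26]{JY26} S.~Jubert and C.~Yin. On the effective Yau--Tian--Donaldson conjecture for projective bundles. arXiv:2602.13133.
\bibitem[Kol07]{Kol07} J.~Koll\'ar. \textit{Lectures on Resolution of Singularities}. Princeton University Press, 2007.
\bibitem[Leg11]{Leg11} E.~Legendre. Toric geometry of convex quadrilaterals. \textit{J. Symplectic Geom.} 9, 2011.
\bibitem[Liu26]{Liu26} J.~Liu. Disproof of the Yau--Tian--Donaldson conjecture. arXiv:2608.19301.
\bibitem[LLS21]{LLS21} A.-M.~Li, Z.~Lian and L.~Sheng. Extremal metrics on toric manifolds and homogeneous toric bundles. arXiv:2110.08491.
\bibitem[LS94]{LS94} C.~LeBrun and S.~Simanca. Extremal K\"ahler metrics and complex deformation theory. \textit{Geom. Funct. Anal.} 4, 1994.
\bibitem[OS17]{OS17} J.~Ob{\l}\'oj and P.~Siorpaes. Structure of martingale transports in finite dimensions. arXiv:1702.08433.
\bibitem[ST24]{ST24} W.~Schachermayer and B.~Tschiderer. The decomposition of stretched Brownian motion into Bass martingales. arXiv:2406.10656.
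\bibitem[Sze06]{Sze06} G.~Sz\'ekelyhidi. Extremal metrics and K-stability. PhD thesis, arXiv:math/0611002.
\bibitem[Sze08]{Sze08} G.~Sz\'ekelyhidi. Optimal test-configurations for toric varieties. \textit{J. Differential Geom.} 80, 2008.
\bibitem[Tha96]{Tha96} M.~Thaddeus. Geometric invariant theory and flips. \textit{J. Amer. Math. Soc.} 9, 1996.
\bibitem[Tru26]{Tru26} A.~Trusiani. A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations. arXiv:2605.30063.
\bibitem[WZ11]{WZ11} X.-J.~Wang and B.~Zhou. On the existence and nonexistence of extremal metrics on toric K\"ahler surfaces. \textit{Adv. Math.} 226, 2011.
\bibitem[ZZ08]{ZZ08} B.~Zhou and X.~Zhu. Relative K-stability and modified K-energy on toric manifolds. \textit{Adv. Math.} 219, 2008.
\end{thebibliography}}

\end{document}
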